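\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\title[Generic and almost sure blow-up for the Euler equations]
{On generic and almost sure blow-up for the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $3$D Euler equations on $\RR^3$ and $\TT^3$, without any symmetry, in the critical Besov space $B^1_{\infty,1}$. We construct an arbitrarily small field $w$ in this space such that the solution with datum $v+w$ blows up in finite time for an open dense set of smooth $v$, and for almost every $v$ with respect to any probability measure given in advance.
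\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be either $\RR^3$ or $\TT^3=(\RR/2\pi\ZZ)^3$. The velocity $u$ and the pressure $\pi$ of an ideal incompressible fluid filling $D$ obey
\begin{equation}\label{E}
\left\lbrace
\begin{array}{l}
\partial_t u+(u\cdot\nabla)u+\nabla \pi=0,\\
\diver u=0,\\
u_{|t=0}=u_0.
\end{array}
\right.
\end{equation}
This system is locally well-posed in $H^s$ for $s>5/2$, see Kato \cite{Kato}. It remains so in the critical spaces $B^{1+3/p}_{p,1}$, by the works of Chae \cite{Chae} and of Pak and Park \cite{PP}. The largest of these spaces is $B^1_{\infty,1}$, and its elements are of class $C^1$.

Global solutions are known under symmetry assumptions. Axisymmetric flows without swirl were treated by Ukhovskii and Yudovich \cite{UY}, Shirota and Yanagisawa \cite{SY} and Danchin \cite{Da}. Abidi, Hmidi and Keraani \cite{AHK} reached the critical spaces for such flows when $\omega_0/r\in L^{3,1}$, extending the planar theorem of Vishik \cite{Vi}.

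It is now known that singularities do occur. Elgindi \cite{El} found axisymmetric $C^{1,\alpha}$ solutions which blow up. Another mechanism is given in \cite{CMZZ}, and the whole range $\alpha<1/3$ is covered in \cite{Sh,Ch,SWZZ,BC}. A blow-up with bounded vorticity is announced in \cite{Bd}. Chen and Hou \cite{CH} treated smooth data in the presence of a boundary. Very recently, smooth data leading to blow-up without boundary and without force were constructed in \cite{OA,Zh,ABC}, following the multi-scale approach of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}.

These singular solutions are very special. They are either confined to a symmetry class or selected by an infinite sequence of precise choices, and the stability theorems of \cite{EGM,CH} concern axisymmetric perturbations. Moreover, Vasseur and Vishik \cite{VV} showed that a smooth solution is linearly unstable as it approaches a singularity. So one may still hope that a typical solution is global, as happens for several dispersive equations with random data \cite{BT}. The question addressed here is whether blow-up is exceptional.

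\

We denote by $\BB$ the separable Banach space of divergence free fields on $D$ such that
$$
\|u\|:=\|u\|_{B^1_{\infty,1}}+\|u\|_{L^2}<\infty,
$$
and by $\HH^s$ the divergence free fields of $H^s$. For $u_0\in\BB$, we write $T^*(u_0)$ for the lifespan of the solution in $\BB$. If it is finite, then $\|\nabla u(t)\|_{L^\infty}$ is unbounded as $t\to T^*$. Here is our main result.

\begin{theo}\label{main}
Let $s\in]5/2,\infty]$, let $\mu$ be a Borel probability measure on $\BB$, let $O\subset D$ be a ball and let $\varepsilon>0$. There exists $w\in\BB$ with $\|w\|\le\varepsilon$, supported in $\overline O$ and $C^\infty$ outside a compact set of Hausdorff dimension zero, such that the two sets
$$
\GG_\pm=\big\{v\in\BB,\ T^*(v\pm w)=\infty\big\}
$$
have the following properties.
\begin{itemize}
\item[i)] $\GG_\pm\cap\HH^s$ is nowhere dense in $\HH^s$.
\item[ii)] $\mu(\GG_\pm)=0$.
\end{itemize}
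\end{theo}

Thus one fixed perturbation makes an open dense set of smooth flows singular, whatever their size and shape. In probabilistic terms, one additional Gaussian mode is enough to destroy global regularity in any ensemble.

\begin{coro}\label{gauss}
Let $v$ be a random variable with values in $\BB$ and let $g$ be an independent standard Gaussian variable. For every $\varepsilon>0$ there is a deterministic $w\in\BB$ with $\|w\|\le\varepsilon$ such that $T^*(v+gw)<\infty$ almost surely. In particular, there are centered Gaussian measures with full support in $\BB$ for which almost every solution blows up.
\end{coro}

For families of data whose solutions live long enough there is no exceptional set, and the lifespan is estimated explicitly.

\begin{theo}\label{unif}
There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le M$ and $T=CM^3\varepsilon^{-4}$. Let $\KK$ be a subset of $\{\|v\|\le M\}$ which is either compact in $\BB$ or bounded in $\HH^s$ for some $s>5/2$. Assume that the solutions with data in $\KK$ exist beyond $T$ and are uniformly Lipschitz on $[0,T]$. Then there is $w\in\BB$ with $\|w\|\le\varepsilon$ such that
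$$
T^*(v\pm w)\le T\qquad\hbox{for every } v\in\KK.
$$
\end{theo}

\begin{rema}
By the estimates of \cite{AHK} and Proposition \ref{stab} below, Theorem \ref{unif} applies to all the axisymmetric data without swirl in a given ball of $\HH^s(\RR^3)$, together with an $\HH^s$-neighborhood of this set. A single small $w$ makes all these flows blow up.
\end{rema}

\begin{rema}
Theorem \ref{main} ii) shows that the set of data which blow up is not Haar null in $\BB$. In other words, global regularity is not prevalent in the sense of \cite{Chr,HSY}.
\end{rema}

\begin{rema}
The critical regularity of $w$ is essential to our proof, which gives no H\"older bound for $\nabla w$. We do not decide whether $w$ can be taken smooth, which would mean that blow-up is generic for smooth data. Neither do we obtain an open set for the norm of $\BB$, or a description of the singularity.
\end{rema}

The proof rests on two observations. First, a wave of very high frequency and of size $\sigma$ in $\BB$ hardly moves the particles, but it changes the deformation gradient along a trajectory by an explicit rank-one matrix. We show that nine well chosen changes of this kind increase the time integral of the vorticity in a superlinear way, \emph{whatever the underlying flow is}. Second, waves with disjoint supports and comparable frequencies have together the same $B^1_{\infty,1}$ norm as one of them. We can therefore offer all the possible waves near every point, at no extra cost, and each flow finds among them the ones it needs. An exhaustion argument then passes from families of flows to generic flows.

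The waves are those of Craik and Criminale \cite{CC}, localized as in \cite{LH,FV}. Their use in a blow-up cascade is due to \cite{OA,ABC}, and treating the phase as an independent variable is classical in nonlinear geometric optics, see \cite{Che}. The iteration of norm inflation goes back to Bourgain and Li \cite{BL}, and successive rank-one changes are the laminates of the calculus of variations \cite{Mu}. No blow-up theorem is used in what follows.

\

Section 2 contains the local theory. Section 3 studies the rank-one changes, which only involves ordinary differential equations. The results above are proved in Section 4, and a stability estimate is established in the appendix.

\section{Notations and preliminaries}

The letters $C,c$ denote positive constants, which are absolute unless a dependence is indicated. For matrices, $|\cdot|$ is the operator norm, $(\nabla u)_{ij}=\partial_ju_i$ and $(a\otimes b)y=(b\cdot y)a$. If $\det F=1$, then
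\begin{equation}\label{cof}
Fy\times Fy'=F^{-T}(y\times y'),\qquad 1\le|F^{-1}|\le|F|^2.
\end{equation}

$\bullet$ We use the nonhomogeneous Littlewood--Paley operators $\Delta_q$ and $S_q$ of \cite{BCD}, and
$$
\|f\|_{B^s_{\infty,1}}=\sum_{q\ge-1}2^{qs}\|\Delta_qf\|_{L^\infty}.
$$
A field is called smooth if it belongs to $H^\infty=\bigcap_kH^k$. For $v\in\BB$ the fields $S_qv$ are smooth and converge to $v$ in $\BB$. We fix $C_*\ge1$ such that $\|\curl v\|_{L^\infty}\le C_*\|v\|$.

$\bullet$ The following statement is classical, see \cite{PP} and \cite[Chapter 7]{BCD}.

\begin{prop}\label{local}
For $v\in\BB$, the system \eqref{E} with datum $v$ has a unique maximal solution $u_v\in\mathcal C([0,T^*(v)[;\BB)$. It exists and satisfies $\|u_v(t)\|\le C\|v\|$ for $t\le c/\|v\|$. If $T<T^*(v)$ and
\begin{equation}\label{L}
\|v\|\le L,\qquad \|\nabla u_v\|_{L^\infty([0,T]\times D)}\le L,
\end{equation}
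then $\|u_v(t)\|\le C(L,T)$ and $\|u_v(t)\|_{H^k}\le C(k,L,T)\|v\|_{H^k}$ on $[0,T]$, for every integer $k\ge3$.
\end{prop}

Let $\psi_v$ be the flow of $u_v$. We write $F_v(x)$ for the matrix-valued function $t\mapsto\nabla\psi_v(t,x)$. For such functions we set
$$
|F|_T=\sup_{0\le t\le T}\big(|F(t)|+|\dot F(t)|\big).
$$
The next result is proved in the appendix. It is important that its constants involve no higher norm.

\begin{prop}\label{stab}
Given $L$ and $T$, there are $\delta_0,K_0>0$ with the following property. If $T^*(v)>T$, if \eqref{L} holds and if $\|v'-v\|<\delta_0$, then $T^*(v')>T$ and
$$
\|\nabla u_{v'}\|_{L^\infty([0,T]\times D)}\le L+1,\qquad
\sup_{x\in D}|F_{v'}(x)-F_v(x)|_T\le K_0\|v'-v\|.
$$
\end{prop}

$\bullet$ Let $\KK\subset\BB$. We say that the pair $(\KK,T)$ is \emph{regular} if there is $L$ such that $T^*(v)>T$ and \eqref{L} hold for all $v\in\KK$, and if
\begin{equation}\label{tail}
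\lim_{q\to\infty}\ \sup_{v\in\KK}\|v-S_qv\|=0.
\end{equation}
Condition \eqref{tail} holds for compact subsets of $\BB$ and for bounded subsets of $\HH^s$, $s>5/2$, and it is invariant under translations. Proposition \ref{stab} therefore gives the following facts.
\begin{itemize}
\item[(R1)] If $\KK$ is compact and $T^*>T$ on $\KK$, then $(\KK,T)$ is regular.
\item[(R2)] If $T^*(v+w)>T$, with $v\in\HH^s$ and $w\in\BB$, then $(\KK+w,T)$ is regular for every sufficiently small neighborhood $\KK$ of $v$ in $\HH^s$.
\item[(R3)] If $(\KK,T)$ is regular, then so is $(\KK+w,T)$ for all $w$ small enough in $\BB$.
\end{itemize}

\section{Geometric properties of the deformation gradient}

We call \emph{history} a function $F\in\mathcal C^1([0,T];SL_3(\RR))$ such that $F(0)=I$ and
\begin{equation}\label{cauchy}
(F^T\dot F-\dot F^TF)\,y=\omega_F\times y\qquad\hbox{for all } y\in\RR^3,
\end{equation}
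where the vector $\omega_F$ does not depend on time. Its \emph{vorticity} is $F(t)\omega_F$. For smooth $v$, Cauchy's formula $(\curl u_v)\circ\psi_v=F_v\curl v$ says exactly that $F_v(x)$ is a history, with $\omega_{F_v(x)}=\curl v(x)$. This extends to $v\in\BB$ by Proposition \ref{stab}.

A \emph{layer} is a couple $(\xi,b)$ of vectors with $|\xi|=1$ and $b\cdot\xi=0$. Its \emph{strength} is $|b|$. Let $P_\xi$ be the orthogonal projection onto $\xi^\perp$ and let $G=F^TF$. Since $P_\xi G$ is positive definite on $\xi^\perp$, the linear equation
\begin{equation}\label{zeta}
P_\xi\big(G\dot\zeta+\omega_F\times\zeta\big)=b,\qquad \zeta(0)=0,
\end{equation}
has a unique solution with values in $\xi^\perp$. We set
$$
\LL_{\xi,b}F=F\,(I+\zeta\otimes\xi).
$$

\begin{lemm}\label{layer}
The function $F'=\LL_{\xi,b}F$ is a history and $\omega_{F'}=\omega_F+\xi\times b$. The map $(F,\xi,b)\mapsto F'$ is Lipschitz on bounded sets for the norm $|\cdot|_T$, and
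\begin{equation}\label{zeta2}
P_\xi\big(G\ddot\zeta+2F^T\dot F\dot\zeta\big)=0,\qquad \dot\zeta(0)=b.
\end{equation}
\end{lemm}

\begin{proof}
We have $\det F'=1$ because $\zeta\cdot\xi=0$. Let $A=F^T\dot F-\dot F^TF$. Expanding, we find
\begin{align*}
F'^T\dot F'-\dot F'^TF'&=A+(G\dot\zeta+A\zeta)\otimes\xi-\xi\otimes(G\dot\zeta+A\zeta)\\
&=A+b\otimes\xi-\xi\otimes b,
\end{align*}
and $(b\otimes\xi-\xi\otimes b)y=(\xi\times b)\times y$. The Lipschitz bound follows from Gronwall's lemma, once \eqref{zeta} is written as
$$
(P_\xi GP_\xi+\xi\otimes\xi)\dot\zeta=b-P_\xi(\omega_F\times\zeta).
$$
Finally \eqref{zeta2} is the derivative of \eqref{zeta}, since $\dot G+A=2F^T\dot F$.
\end{proof}

Our first estimate converts deformation into vorticity.

\begin{lemm}\label{vort}
Let $F$ be a history, let $J\subset[0,T]$ be an interval and let $\sigma>0$. There is a layer of strength $\sigma$ such that $F'=\LL_{\xi,b}F$ satisfies
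$$
\int_J|F'\omega_{F'}|\,dt\ge\frac\sigma3\int_J|F^{-1}|^{\frac12}dt.
$$
\end{lemm}

\begin{proof}
Since $|F^{-1}|^{1/2}\le\sum_j|F^{-T}e_j|^{1/2}$, we can choose $\xi$ in the canonical basis so that
$$
\int_J|F^{-T}\xi|^{\frac12}dt\ge\frac13\int_J|F^{-1}|^{\frac12}dt.
$$
Put $m=\omega_F\cdot\xi$. By Lemma \ref{layer},
$$
F'\omega_{F'}=F\omega_F+Fy,\qquad y:=\xi\times b+m\zeta\in\xi^\perp.
$$
Let $g$ be the restriction of $P_\xi G$ to $\xi^\perp$. As $P_\xi(\omega_F\times\zeta)=m\,\xi\times\zeta$, equation \eqref{zeta} reads $g\dot\zeta=-\xi\times y$. Hence
$$
\dot y=-m\,g^{-1}(\xi\times y).
$$
The matrix of this planar system is the product of a symmetric and an antisymmetric matrix. It is trace free, so the system preserves areas.

Let $y_1,y_2$ correspond to two orthogonal choices of $b$ of length $\sigma$. Then $y_1\times y_2=\pm\sigma^2\xi$ at all times, and \eqref{cof} gives $|Fy_1||Fy_2|\ge\sigma^2|F^{-T}\xi|$. Thus one of the two choices satisfies
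$$
\int_J|Fy|\,dt\ge\sigma\int_J|F^{-T}\xi|^{\frac12}dt.
$$
Changing $b$ into $-b$ changes $y$ into $-y$, and $|F\omega_F+Fy|+|F\omega_F-Fy|\ge2|Fy|$. So one of the two signs is suitable.
\end{proof}

The second estimate goes the other way and is the key point. It uses only layers which are tangent to the vortex line. They leave the stretching of this line unchanged, so their effects can be compounded.

\begin{lemm}\label{planar}
There is an absolute constant $N_0\ge1$ with the following property. Let $F$ be a history and let $e$ be a unit vector with $\omega_F\in\RR e$. Let $J\subset[t_0,T]$ be an interval of positive length, and assume that
$$
N:=\sigma\int_0^{t_0}|F(t)e|\,dt\ge N_0.
$$
Then at most eight successive layers of strength $\sigma$ transform $F$ into a history $F'$ such that
$$
\frac1{|J|}\int_J|F'^{-1}|^{\frac12}dt\ge N^2.
$$
\end{lemm}

\begin{proof}
Let $\mathbb S$ be the unit circle of $e^\perp$ and put
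$$
a(t)=|F(t)e|,\qquad \kappa(t,\xi)=a(t)^{-\frac12}|F(t)^{-T}\xi|,\qquad \Lambda(t)=\max_{\xi\in\mathbb S}\kappa(t,\xi).
$$
By \eqref{cof}, $\kappa^2$ is a positive quadratic form on $e^\perp$ with determinant one. Therefore
\begin{equation}\label{kappa}
\Lambda\ge1,\qquad \kappa\ge\Lambda^{-1}\ \hbox{ on }\mathbb S,\qquad\int_{\mathbb S}\kappa^{-2}d\xi=2\pi.
\end{equation}
Moreover $|F^{-1}|\ge\max(a^{1/2}\Lambda,a^{-1})\ge\Lambda^{2/3}$. It is thus enough to make the quantity
$$
\Psi(F):=\frac1{|J|}\int_J\Lambda^{\frac13}dt\ge1
$$
as large as $N^2$.

\smallskip
$\bullet$ {\sl Effect of one layer.} For $\xi\in\mathbb S$, let $\eta=e\times\xi$ and $F_\pm=\LL_{\xi,\pm\sigma\eta}F$. Then $F_\pm e=Fe$ and $\omega_{F_\pm}=\omega_F\pm\sigma e$. So the hypotheses, the function $a$ and the number $N$ are the same for $F_\pm$ as for $F$.

Since $\omega_F\cdot\xi=0$, equation \eqref{zeta} reduces to $g\dot\zeta=\pm\sigma\eta$. In the basis $(e,\eta)$ of $\xi^\perp$ we have $e\cdot ge=a^2$ and $\det g=|F^{-T}\xi|^2$. Hence $\eta\cdot g^{-1}\eta=a\kappa^{-2}$, and
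$$
\eta\cdot\zeta(t)=\pm z(t,\xi),\qquad z(t,\xi):=\sigma\int_0^ta\,\kappa^{-2}dt'.
$$
The function $z$ increases with $t$, and by \eqref{kappa}
\begin{equation}\label{meanz}
\int_{\mathbb S}z(t_0,\xi)\,d\xi=2\pi N.
\end{equation}
Now $F_\pm^{-T}\eta=F^{-T}\eta\mp zF^{-T}\xi$, so $\max(\Lambda_+,\Lambda_-)\ge z\kappa$ at each time. Integrating over $J$, we get
\begin{equation}\label{pm}
\Psi(F_+)+\Psi(F_-)\ge z(t_0,\xi)^{\frac13}f(\xi),\qquad f(\xi):=\frac1{|J|}\int_J\kappa(t,\xi)^{\frac13}dt.
\end{equation}

$\bullet$ {\sl Choice of the direction.} Write $\Psi=\Psi(F)$. Let $\xi_0$ minimize $f$ on $\mathbb S$, and let $\phi$ be the angle between $\xi_0$ and $\xi$. When $\sin\phi\neq0$, every vector of $\mathbb S$ is a combination of $\xi$ and $\xi_0$ with coefficients bounded by $1/|\sin\phi|$. Therefore $|\sin\phi|\Lambda\le\kappa(\cdot,\xi)+\kappa(\cdot,\xi_0)$, which gives
$$
|\sin\phi|^{\frac13}\Psi\le f(\xi)+f(\xi_0)\le2f(\xi).
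$$
On the other hand, $f\ge\Psi^{-1}$ by \eqref{kappa} and Jensen's inequality. It follows that
$$
\int_{\mathbb S}f^{-3}d\xi\le\int_0^{2\pi}\min\Big(\frac8{\Psi^3|\sin\phi|},\Psi^3\Big)d\phi\le C\,\frac{1+\log\Psi}{\Psi^3}\cdot
$$
Comparing with \eqref{meanz}, we find $\xi$ such that $z(t_0,\xi)f(\xi)^3\ge cN\Psi^3/(1+\log\Psi)$. By \eqref{pm}, one of the two signs then satisfies
$$
\Psi(F_\pm)\ge c\Big(\frac N{1+\log\Psi}\Big)^{\frac13}\Psi.
$$
If $\Psi\le N^2$ and $N_0$ is large enough, the right-hand side is at least $N^{1/4}\Psi$. Starting from $\Psi\ge1$, we reach $N^2$ in at most eight steps.
\end{proof}

We measure the size of a history by
$$
\Phi_T(F)=\max_{0\le t\le T}\Big(1-\frac tT\Big)\int_0^t|F(t')\omega_F|\,dt'.
$$
This functional is Lipschitz on bounded sets of histories.

\begin{prop}\label{gain}
Let $F$ be a history on $[0,T]$ and let $\sigma>0$.
\begin{itemize}
\item[i)] One layer of strength $\sigma$ transforms $F$ into a history $F'$ with $\Phi_T(F')\ge\sigma T/12$.
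\item[ii)] Assume that $|\omega_F|\le M$, $\Phi_T(F)\ge\Phi>0$ and $\sigma\Phi\ge N_0M$. Then at most nine layers of strength $\sigma$ transform $F$ into a history $F'$ with
$$
\Phi_T(F')\ge\frac{\sigma T}{12}\Big(\frac{\sigma\Phi}M\Big)^2.
$$
\end{itemize}
\end{prop}

\begin{proof}
i) Apply Lemma \ref{vort} with $J=[0,T/2]$ and use $|F^{-1}|\ge1$.

ii) Let $t_0\in]0,T[$ realize the maximum defining $\Phi_T(F)$. Put $\theta=1-t_0/T$, $e=\omega_F/|\omega_F|$ and $J=[t_0,t_0+\theta T/2]$. The number $N$ of Lemma \ref{planar} satisfies $N\ge\sigma\Phi/(\theta M)\ge N_0$. We apply Lemma \ref{planar} and then Lemma \ref{vort}. As $1-t/T=\theta/2$ at the right end of $J$, we obtain
$$
\Phi_T(F')\ge\frac\theta2\cdot\frac\sigma3\cdot\frac{\theta T}2\,N^2\ge\frac{\sigma T}{12}\Big(\frac{\sigma\Phi}M\Big)^2.\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that layers are produced by actual solutions of \eqref{E}, then that they can be produced for a whole family of flows at once. In this section $O$ is a nonempty bounded open subset of $D$, and all perturbations are divergence free.

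\subsection{Estimates for oscillating solutions}

We fix the following finite collection of data.
\begin{itemize}
\item Distinct points $x_i\in O$, and functions $\chi_i\in C_c^\infty(O;[0,1])$ with disjoint supports such that $\chi_i=1$ near $x_i$.
\item Vectors $\ell_i\in\ZZ^3$ with $R\le|\ell_i|\le2R$, for some $R\ge1$.
\item Layers $(\xi_i,b_i)$ of strength at most $\sigma$, with $\xi_i=\ell_i/|\ell_i|$.
\end{itemize}
For $h^{-1}\in\NN$, let $x_i^h$ be a point of $2\pi h\ZZ^3$ closest to $x_i$, and let
$$
w_h(x)=h^2\curl\sum_i\frac{\chi_i(x)}{|\ell_i|^2}\cos\Big(\frac{\ell_i\cdot x}h\Big)\,\xi_i\times b_i.
$$
For small $h$ we have $\|w_h\|_{L^\infty}\le C\sigma h/R$ and $\|\nabla^2w_h\|_{L^\infty}\le C\sigma R/h$, because the supports are disjoint. Hence
$$
2^q\|\Delta_qw_h\|_{L^\infty}\le C\sigma\min\Big(\frac{2^qh}R,\frac R{2^qh}\Big).
$$
Since also $\|w_h\|_{L^2}\to0$, we get for small $h$
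\begin{equation}\label{size}
\|w_h\|\le C\sigma,
\end{equation}
with a constant which does not depend on the number of points $x_i$.

\begin{prop}\label{wave}
Let $\mathcal V\subset\BB$ be bounded in every $H^k$. Assume that $T^*(v)>T$ and that \eqref{L} holds for all $v\in\mathcal V$. Then, for $h$ small enough and all $v\in\mathcal V$, we have $T^*(v+w_h)>T$ and
\begin{gather}
\|\nabla u_{v+w_h}\|_{L^\infty([0,T]\times D)}\le L+1+C(L,T)\sigma,\label{w1}\\
\big|F_{v+w_h}(x_i^h)-\LL_{\xi_i,b_i}F_v(x_i)\big|_T\le Kh.\label{w2}
\end{gather}
The constant $K$ is independent of $h$ and $v$.
\end{prop}

\begin{proof}
In this proof, $K$ and the symbols $O(h)$ may depend on everything except $h$ and $v$. We write $\psi=\psi_v$, $F=\nabla\psi$ and $G=F^TF$. By Proposition \ref{local}, all the space derivatives of $F$ and $\dot F$ are bounded by such constants.

\smallskip
$\bullet$ {\sl The equation with an additional variable.} Let $u'$ be another smooth solution of \eqref{E}. Define the divergence free field $z$ by
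$$
u'\circ\psi=\dot\psi+Fz.
$$
The acceleration of $u'$ at the point $\psi(t,x)$ is $(\partial_t+z\cdot\nabla)(\dot\psi+Fz)$. Subtracting the equation of $u_v$ and multiplying by $F^T$, we get, for some scalar function $p$,
\begin{equation}\label{zeq}
G(\partial_tz+z\cdot\nabla z)+2F^T\dot Fz+F^T(z\cdot\nabla F)z+\nabla p=0.
\end{equation}

For functions of $(x,\theta)\in D\times\TT^3$ we put $\nabla_h=\nabla_\theta+h\nabla_x$. Let $\mathbb P_h$ be the orthogonal projection in $L^2(D\times\TT^3)$ onto the fields with $\nabla_h\cdot V=0$. It is a Fourier multiplier, so it commutes with all derivatives.

Let $\zeta_i(t,x)$ be the solution of \eqref{zeta} for the history $F_v(x)$ and the layer $(\xi_i,b_i)$. By Gronwall's lemma, $|\dot\zeta_i|\le C(L,T)\sigma$. We define
\begin{align*}
Z_{\rm app}&=\nabla_h\times\sum_i\frac{\chi_i}{|\ell_i|^2}\cos(\ell_i\cdot\theta)\,\xi_i\times\dot\zeta_i,\\
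Z_0&=\sum_i\frac{\chi_i}{|\ell_i|}\sin(\ell_i\cdot\theta)\,\dot\zeta_i.
\end{align*}
Then $Z_{\rm app}-Z_0$ and its time derivative are $O(h)$ in every $H^k(D\times\TT^3)$, and $w_h(x)=hZ_{\rm app}(0,x,x/h)$.

For $\vartheta\in\TT^3$, let $u^\vartheta$ be the solution with datum $v+hZ_{\rm app}(0,x,x/h+\vartheta)$, and let $z^\vartheta$ be the associated field. These solutions depend smoothly on $\vartheta$ on their common interval of existence. On this interval we define $Z$ by
$$
z^\vartheta(t,x)=hZ(t,x,x/h+\vartheta).
$$
Then $\nabla_h\cdot Z=0$, $Z(0)=Z_{\rm app}(0)$, and \eqref{zeq} becomes
\begin{equation}\label{Zeq}
\mathbb P_h\Big[G(\partial_tZ+Z\cdot\nabla_hZ)+2F^T\dot FZ+hF^T(Z\cdot\nabla_xF)Z\Big]=0.
\end{equation}

The field $Z_{\rm app}$ solves \eqref{Zeq} up to an error $O(h)$ in every $H^k$. Indeed, $Z_0\cdot\nabla_\theta Z_0=0$, because the supports are disjoint and $\dot\zeta_i\cdot\ell_i=0$. Moreover, by \eqref{zeta2}, there are smooth scalar functions $\rho_i(t,x)$ such that
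\begin{align*}
G\partial_tZ_0+2F^T\dot FZ_0&=\sum_i\chi_i\rho_i\sin(\ell_i\cdot\theta)\,\ell_i\\
&=-\nabla_h\sum_i\chi_i\rho_i\cos(\ell_i\cdot\theta)+O(h).
\end{align*}

$\bullet$ {\sl The error estimate.} Let $E=Z-Z_{\rm app}$. The space $H^5(D\times\TT^3)$ is an algebra and embeds in $W^{1,\infty}$. As long as $\|E\|_{H^5}\le1$, we therefore have
\begin{equation}\label{Eeq}
\mathbb P_h\big[G(\partial_tE+Z\cdot\nabla_hE)-f\big]=0,\qquad \|f\|_{H^5}\le K(h+\|E\|_{H^5}).
\end{equation}

Suppose that $\nabla_h\cdot V=0$ and $\mathbb P_h(GV-V')=0$. Then $\|V\|_{H^k}\le K\|V'\|_{H^k}$. This follows by induction on $k$, applying $\partial^\alpha$ with $|\alpha|=k$ and taking the scalar product with $\partial^\alpha V$, since $G$ is uniformly positive. With $V=\partial_tE$, it gives
$$
\|\partial_tE\|_{H^4}\le K(h+\|E\|_{H^5}).
$$

We now apply $\partial^\alpha$, $|\alpha|\le5$, to \eqref{Eeq} and take the scalar product with $\partial^\alpha E$. The commutator $[\partial^\alpha,G]\partial_tE$ is controlled by the last estimate. The commutator $[\partial^\alpha,G\,Z\cdot\nabla_h]E$ is bounded in $L^2$ by $K\|E\|_{H^5}$, by the usual Moser inequality. Since $\nabla_h\cdot Z=0$, the remaining transport term equals
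$$
-\frac h2\int\partial^\alpha E\cdot(Z\cdot\nabla_xG)\,\partial^\alpha E.
$$
Altogether,
$$
\frac d{dt}\sum_{|\alpha|\le5}\int\partial^\alpha E\cdot G\,\partial^\alpha E\le K\big(h^2+\|E\|_{H^5}^2\big).
$$
As $E(0)=0$, we obtain $\|E\|_{H^5}\le Kh$ for small $h$ and $t\le T$, on the common interval of existence. Consequently, uniformly in $x$ and $\vartheta$,
\begin{equation}\label{gradz}
h^{-1}z^\vartheta=Z_0+O(h),\qquad \nabla z^\vartheta=\sum_i\chi_i\cos(\ell_i\cdot\theta)\,\dot\zeta_i\otimes\xi_i+O(h),
\end{equation}
where $\theta=x/h+\vartheta$. Since
$$
\nabla u^\vartheta\circ\psi=\nabla u_v\circ\psi+F\,\nabla z^\vartheta F^{-1}+O(h),
$$
the bound \eqref{w1} holds for all the $u^\vartheta$. By Proposition \ref{local} they exist beyond $T$.

\smallskip
$\bullet$ {\sl Proof of \eqref{w2}.} We take $\vartheta=0$. The flow of $u_{v+w_h}$ is $\psi\circ Y$, where $Y$ is the flow of $z^0$. Let $y(t)=Y(t,x_i^h)$. By \eqref{gradz}, $\dot y=O(h)$, so $y(t)=x_i+O(h)$ stays in the region where $\chi_i=1$. In this region $\ell_i\cdot Z_0=0$, so the phase $\ell_i\cdot y(t)/h$ has derivative $O(h)$. Its initial value belongs to $2\pi\ZZ$. Therefore
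$$
\nabla z^0(t,y(t))=\dot\zeta_i(t,x_i)\otimes\xi_i+O(h).
$$
Since $\xi_i\cdot\zeta_i=0$, integration of $\partial_t\nabla Y=\nabla z^0\,\nabla Y$ gives
$$
\nabla Y(t,x_i^h)=I+\zeta_i(t,x_i)\otimes\xi_i+O(h)\quad\hbox{in }\mathcal C^1([0,T]).
$$
The chain rule yields \eqref{w2}.
\end{proof}

\subsection{Simultaneous realization of the layers}

\begin{prop}\label{real}
There is an absolute constant $C_1\ge1$ with the following property. Consider finitely many regular pairs, and let $\sigma,\delta>0$. There exist $w\in C_c^\infty(O)$ with $\|w\|\le C_1\sigma$ and a finite set $\Sigma\subset O$ such that, for each of the given pairs $(\KK,T)$ and for both signs:
\begin{itemize}
\item[i)] The pair $(\KK\pm w,T)$ is regular.
\item[ii)] Let $v\in\KK$ and $x\in O$, and let $F'$ be obtained from $F_v(x)$ by at most nine layers of strength at most $\sigma$. Then $|F_{v\pm w}(x')-F'|_T\le\delta$ for some $x'\in\Sigma$.
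\end{itemize}
\end{prop}

\begin{proof}
We first treat the case of one layer. The parameters are chosen in three steps, so as to suit all the given pairs.

By \eqref{tail} and Proposition \ref{stab}, for large $q$ the set $\mathcal V=S_q\KK$ satisfies the hypotheses of Proposition \ref{wave}, with a constant $L$ independent of $q$. According to \eqref{size} and \eqref{w1}, the data $S_qv\pm w_h$ will then satisfy \eqref{L} with a constant $L'$ depending only on $L$, $T$ and $\sigma$, provided that $h$ is small. We fix $q$ so large that Proposition \ref{stab} allows us to pass from $v$ to $S_qv$, and from $S_qv\pm w_h$ to $v\pm w_h$, with an error at most $\delta'$ on the histories. Here $\delta'$ is a small number at our disposal.

With $q$ fixed, the histories $F_{S_qv}(x)$ are Lipschitz in $x$, uniformly for $v\in\KK$. We choose a finite collection of triples $(x_i,\xi_i,b_i)$, with distinct points $x_i$, which is so dense in the set of all $(x,\xi,b)$ with $x\in O$ and $|b|\le\sigma$ that each $\LL_{\xi,b}F_{S_qv}(x)$ is within $\delta'$ of some $\LL_{\xi_i,b_i}F_{S_qv}(x_i)$. This is possible by Lemma \ref{layer}. We may take each $\xi_i$ parallel to an integer vector $\ell_i$. Replacing the $\ell_i$ by integer multiples, we arrange that $R\le|\ell_i|\le2R$ for some $R$. We then choose the cut-off functions $\chi_i$.

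Finally we take $h$ small, $w=w_h$ and $\Sigma=\{x_i^h\}$. Proposition \ref{wave} gives i). It also gives ii) for one layer, with an error bounded by $\delta'$ times a constant depending only on $L$, $T$ and $\sigma$. The same holds for $-w_h$, which corresponds to the equally dense collection $(x_i,\xi_i,-b_i)$.

For the general case we apply this result nine times, each time to all the pairs produced by the previous step, and we add the nine perturbations. A layer with $b=0$ changes nothing, so we may assume that exactly nine layers are used. All the histories obtained from the $F_v(x)$ by at most nine layers lie in a bounded set known in advance. By the Lipschitz bound of Lemma \ref{layer} on a neighborhood of this set, the final error is at most $\delta$ if each step is accurate enough.
\end{proof}

\subsection{Growth of the vorticity}

We say that a regular pair $(\KK,T)$ has \emph{level $N$ on a set $A$} if, for every $v\in\KK$, there is $x\in A$ with $\Phi_T(F_v(x))\ge N$.

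\begin{prop}\label{amp}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<\beta\le M$. Consider finitely many regular pairs $(\KK,T)$ with $\KK\subset\{\|v\|\le M\}$ and $MT\ge1$. Assume that each of them either has level $C_0(M/\beta)^3$ on $O$ or satisfies $T\ge C_0M^3\beta^{-4}$. Then, for every $N$, there exist $w\in C_c^\infty(O)$ with $\|w\|\le\beta$ and a finite set $\Sigma\subset O$ such that all the pairs $(\KK\pm w,T)$ are regular and have level $N$ on $\Sigma$.
\end{prop}

\begin{proof}
We first apply Proposition \ref{real} with $\sigma=\beta/(2C_1)$ and $\delta$ small. For pairs of the first kind we use the trivial layer, and for pairs of the second kind we use Proposition \ref{gain} i). After a perturbation of norm at most $\beta/2$, all the pairs have level
$$
\Phi_0:=\frac{C_0}{48C_1}\Big(\frac M\beta\Big)^3.
$$

Let $\Phi_k=2^k\Phi_0$ and $\sigma_k=AM\Phi_k^{-1/3}$, where $A$ is an absolute constant such that $A\ge2C_*N_0$ and $A^3\ge144C_*^2$. We choose $C_0$ so large that $\Phi_0\ge1$ and
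$$
C_1\sum_{k\ge0}\sigma_k\le5C_1A\Big(\frac{48C_1}{C_0}\Big)^{\frac13}\beta\le\frac\beta2.
$$
Suppose that the level $\Phi_k$ has been reached with a total perturbation of norm at most $\beta$. The initial vorticities are then bounded by $M'=2C_*M$. We have $\sigma_k\Phi_k\ge AM\ge N_0M'$ and
$$
\frac{\sigma_kT}{12}\Big(\frac{\sigma_k\Phi_k}{M'}\Big)^2=\frac{A^3MT}{48C_*^2}\,\Phi_k\ge3\Phi_k.
$$
By Proposition \ref{gain} ii) and Proposition \ref{real} with $\delta$ small, a further perturbation of norm at most $C_1\sigma_k$ brings all the pairs to the level $\Phi_{k+1}$ on a finite set. We stop as soon as $\Phi_k\ge N$.
\end{proof}

Blow-up will be deduced from the following consequence of Proposition \ref{stab}.

\begin{lemm}\label{crit}
Let $v_n\to v$ in $\BB$, with $T^*(v_n)>T$ and $\sup_x\Phi_T(F_{v_n}(x))\to\infty$. Then $T^*(v)\le T$.
\end{lemm}

\begin{proof}
Otherwise $\sup_x|F_{v_n}(x)|_T$ would be bounded by Proposition \ref{stab}, and so would $\sup_x\Phi_T(F_{v_n}(x))$.
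\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
Take $C=2^7C_0$. The pair $(\KK,T)$ is regular. We apply Proposition \ref{amp} successively for $n=1,2,\dots$, with $2M$ in place of $M$, with $\beta=2^{-n}\varepsilon$ and with $N=C_0(2^{n+2}M/\varepsilon)^3$. The first application is allowed by the size of $T$, and each of the others by the level reached just before. The sum $w$ of the perturbations satisfies $\|w\|\le\varepsilon$, and Lemma \ref{crit} concludes the proof.
\end{proof}

\subsection{Construction of the perturbation}

We now prove Theorem \ref{main}. A difficulty remains. Proposition \ref{amp} says nothing about flows which blow up by themselves too early, and a later perturbation might remove their singularity. We deal with this by capturing a family of flows whenever some admissible perturbation makes it live long enough.

We may assume that $\varepsilon\le1$. For $n\ge1$ we put
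$$
\beta_n=4^{-n-1}\varepsilon,\qquad M_n=n+1,\qquad N_n=C_0(M_n/\beta_n)^3,\qquad T_n=N_n/\beta_n.
$$
Let $(U_j)_{j\ge1}$ be a countable base of nonempty open sets of $\HH^s$. To each $n$ we attach a label $(j,\iota,{\rm top})$ or $(j,\iota,{\rm meas})$, with $j\ge1$ and $\iota=\pm1$, in such a way that each label occurs infinitely often.

\smallskip
$\bullet$ {\sl The induction.} We construct fields $w_n\in C_c^\infty(O)$, decreasing open sets $O_n$, and an increasing sequence of finite lists of triples $(\KK,T,\iota)$. After step $n$, each listed triple will satisfy $\KK\subset\{\|v\|\le n\}$, $T\ge1$ and
\begin{equation}\label{ind}
(\KK+\iota w_n,T)\ \hbox{ is regular and has level $N_{n+1}$ on $O_n$.}
\end{equation}
We start from $w_0=0$, $O_0=O$ and the empty list.

At step $n$, a field $w'$ is called \emph{admissible} if
$$
w'-w_{n-1}\in C_c^\infty(O_{n-1}),\qquad \|w'-w_{n-1}\|\le3\beta_n,
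$$
and if $(\KK+\iota w',T)$ is regular and has level $N_n$ on $O_{n-1}$ for each triple already listed. In particular $w_{n-1}$ is admissible. A set $\KK\subset\{\|v\|\le n\}$ is called a \emph{candidate} in the following cases.
\begin{itemize}
\item The label of $n$ is $(j,\iota,{\rm top})$, and $\KK$ is a nonempty open subset of $U_j$.
\item The label of $n$ is $(j,\iota,{\rm meas})$, and $\KK$ is a compact subset of $\BB$ with $\mu(\KK)>1/j$, disjoint from all the sets already listed with the sign $\iota$.
\end{itemize}
The step \emph{succeeds} if there are an admissible $w'$ and a candidate $\KK$ such that $(\KK+\iota w',T_n)$ is regular, where $\iota$ is the sign in the label. In that case we fix such $w'$ and $\KK$, and we add $(\KK,T_n,\iota)$ to the list. Otherwise the step \emph{fails}, and we take $w'=w_{n-1}$.

In both cases $\|w'\|\le1$. We apply Proposition \ref{amp} in $O_{n-1}$ to the pairs $(\KK+\iota w',T)$ coming from the list, with $M=M_n$, $\beta=\beta_n$ and $N=N_{n+1}$. Its hypothesis holds for the old triples by admissibility, and for the new one by the choice of $T_n$. We obtain $w_n$ with $\|w_n-w'\|\le\beta_n$ and a finite set $\Sigma\subset O_{n-1}$, which we may assume nonempty. We take for $O_n$ a union of balls centered on $\Sigma$, with closure in $O_{n-1}$, whose radii $r$ satisfy $\sum r^{1/n}\le1/n$. Then \eqref{ind} holds.

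Since $\|w_n-w_{n-1}\|\le4\beta_n$, the sequence $w_n$ converges in $\BB$ to a field $w$ with $\|w\|\le\varepsilon/3$, supported in $\overline O$. We have $w=w_n$ outside $\overline{O_n}$. So $w$ is $C^\infty$ outside the compact set $\bigcap_n\overline{O_n}$, which has Hausdorff dimension zero.

\smallskip
$\bullet$ {\sl Two properties of the limit.} We write $\GG_\iota$ for $\GG_\pm$. By \eqref{ind} and Lemma \ref{crit},
\begin{equation}\label{P1}
\KK\cap\GG_\iota=\varnothing\quad\hbox{for every listed triple }(\KK,T,\iota).
\end{equation}
Next we claim that
\begin{equation}\label{P2}
\hbox{if step $n$ fails, then $(\KK+\iota w,T_n)$ is regular for no candidate $\KK$ of this step.}
\end{equation}
Indeed, in that case we have for all $k\ge n$
$$
\|w_k-w_{n-1}\|\le\beta_n+4\sum_{l>n}\beta_l\le3\beta_n.
$$
Together with \eqref{ind}, this shows that $w_k$ is admissible at step $n$. If $(\KK+\iota w,T_n)$ were regular, then so would be $(\KK+\iota w_k,T_n)$ for large $k$, by (R3), and step $n$ would have succeeded.

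\smallskip
$\bullet$ {\sl Proof of i).} Fix $j$ and $\iota$. If some step with label $(j,\iota,{\rm top})$ succeeds, then by \eqref{P1} the set $U_j$ contains a nonempty open set disjoint from $\GG_\iota$.

Suppose now that all these steps fail and that $v\in U_j\cap\GG_\iota$. Choose $n>\|v\|$ with this label. By (R2), a small open neighborhood $\KK$ of $v$ in $U_j$ is a candidate at step $n$ and $(\KK+\iota w,T_n)$ is regular. This contradicts \eqref{P2}, so $U_j\cap\GG_\iota$ is empty.

In all cases $U_j$ contains a nonempty open set disjoint from $\GG_\iota$, which proves i).

\smallskip
$\bullet$ {\sl Proof of ii).} By Proposition \ref{stab}, $\GG_\iota$ is a countable intersection of open sets, hence a Borel set. Assume that $\mu(\GG_\iota)>1/j$ for some $j$. Since $\BB$ is a separable Banach space, there is a compact set $\KK\subset\GG_\iota$ with $\mu(\KK)>1/j$. By \eqref{P1} it is disjoint from all the sets listed with the sign $\iota$. It is therefore a candidate at every large step with label $(j,\iota,{\rm meas})$, and $(\KK+\iota w,T_n)$ is regular for all $n$ by (R1). According to \eqref{P2}, all these steps succeed. They produce infinitely many disjoint sets of measure larger than $1/j$, which is absurd. Theorem \ref{main} is proved. \qed

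\begin{proof}[Proof of Corollary \ref{gauss}]
Apply Theorem \ref{main} with $\mu$ equal to the law of $v/|g|$. The scaling of \eqref{E} gives
$$
T^*(v+gw)=|g|^{-1}\,T^*\big(v/|g|+{\rm sign}(g)\,w\big),
$$
which is finite almost surely. If $v$ is a centered Gaussian variable with full support, then so is $v+gw$.
\end{proof}

\appendix
\section{Appendix}

We prove Proposition \ref{stab}, which is a quantitative form, in the critical space, of the smooth dependence in Lagrangian variables found by Ebin and Marsden \cite{EM}. The norm $\|\cdot\|$ will also be used for fields which are not divergence free.

We need two estimates. The first one is taken from the appendix of \cite{AHK}. If $\diver u=0$ and $\partial_tf+u\cdot\nabla f=g$, then for $s\in\{0,1\}$
\begin{equation}\label{tr}
\|f(t)\|_{B^s_{\infty,1}}\le Ce^{C\|u\|_{L^1_tB^1_{\infty,1}}}\Big(\|f(0)\|_{B^s_{\infty,1}}+\int_0^t\|g\|_{B^s_{\infty,1}}dt'\Big).
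\end{equation}
The second one is
\begin{equation}\label{prod}
\|V\cdot\nabla f\|_{B^0_{\infty,1}}\le C\|V\|_{B^0_{\infty,1}}\|f\|_{B^1_{\infty,1}}\qquad\hbox{if }\diver V=0.
\end{equation}
It follows from Bony's decomposition. The two paraproducts are bounded since $B^0_{\infty,1}\subset L^\infty$. The remainder is the divergence of $\mathcal R(V,f)$, which is bounded in $B^1_{\infty,1}$. Note that \eqref{prod} applies to $\partial_if'\partial_jf-\partial_jf'\partial_if$, with $V=\partial_if'e_j-\partial_jf'e_i$.

\begin{lemm}\label{lip}
Let $\mathcal U$ be an open ball of $\BB$. Assume that $T^*(v)>T$ and $\sup_{[0,T]}\|u_v(t)\|\le L_1$ for all $v\in\mathcal U$. Then
$$
\sup_x|F_{v'}(x)-F_v(x)|_T\le C(L_1,T)\|v'-v\|\qquad\hbox{for all }v,v'\in\mathcal U.
$$
\end{lemm}

\begin{proof}
Assume first that $v$ and $v'$ are smooth, and let $d=\|v'-v\|$. Constants may depend on $L_1$ and $T$. Let $u$, $\omega$, $\psi$ and $F$ correspond to the datum $v+\tau(v'-v)$, with $\tau\in[0,1]$. Put
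$$
\gamma=\partial_\tau\psi\circ\psi^{-1},\qquad \eta=\partial_\tau\dot\psi\circ\psi^{-1}.
$$
Then $\gamma(0)=0$, $\diver\gamma=0$ and
\begin{equation}\label{geta}
\partial_t\gamma+u\cdot\nabla\gamma=\eta=\partial_\tau u+\gamma\cdot\nabla u.
\end{equation}
The energy estimate for the linearized equation gives $\|\partial_\tau u\|_{L^2}\le Cd$, so that $\|\eta\|_{L^2}\le C(d+\|\gamma\|)$.

Using $\gamma\cdot\nabla u=\omega\times\gamma+\sum_i\gamma_i\nabla u_i$, we compute
$$
\diver\eta=\sum_i\partial_i\gamma\cdot\nabla u_i,\qquad \curl\eta=\Xi+\sum_i\nabla\gamma_i\times\nabla u_i,
$$
where $\Xi=\partial_\tau\omega+\gamma\cdot\nabla\omega-\omega\cdot\nabla\gamma$. Differentiating Cauchy's formula with respect to $\tau$, we find $\Xi\circ\psi=F\curl(v'-v)$. Hence $\Xi$ is divergence free and solves
$$
\partial_t\Xi+u\cdot\nabla\Xi=\Xi\cdot\nabla u,\qquad\Xi(0)=\curl(v'-v).
$$
By \eqref{tr}, \eqref{prod} and Gronwall's lemma, $\|\Xi\|_{B^0_{\infty,1}}\le Cd$. The other terms in $\diver\eta$ and $\curl\eta$ are controlled by \eqref{prod}. Thus
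$$
\|\eta\|\le C\big(\|\eta\|_{L^2}+\|\diver\eta\|_{B^0_{\infty,1}}+\|\curl\eta\|_{B^0_{\infty,1}}\big)\le C(d+\|\gamma\|).
$$
From \eqref{geta}, \eqref{tr} and the $L^2$ estimate for the transport equation, we also have $\|\gamma(t)\|\le C\int_0^t\|\eta\|dt'$. Gronwall's lemma gives $\|\gamma\|+\|\eta\|\le Cd$. Since
$$
\partial_\tau F=(\nabla\gamma\circ\psi)F,\qquad\partial_\tau\dot F=(\nabla\eta\circ\psi)F,
$$
integration in $\tau$ proves the estimate for smooth data.

For general $v\in\mathcal U$, the functions $F_{S_qv}$ therefore form a Cauchy sequence. The solutions $u_{S_qv}$ converge to $u_v$ in $L^2$, hence uniformly since they are equi-Lipschitz. So their flows converge to $\psi_v$, and the limit of $F_{S_qv}$ is $F_v$. The estimate passes to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
By Proposition \ref{local}, there are $L_1$ and $t_1>0$, depending only on $L$ and $T$, with the following property. If $\|v'\|\le L+1$ and $\|\nabla u_{v'}\|_{L^\infty}\le L+1$ on $[0,t]$, with $t\le T$, then $u_{v'}$ exists beyond $t+t_1$ and is bounded by $L_1$ in $\BB$ on $[0,t+t_1]$.

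Let $\mathcal U$ be the ball of center $v$ and radius $\delta_0$, where $\delta_0\le1$ is so small that $\|\nabla v'\|_{L^\infty}\le L+1$ on $\mathcal U$. Suppose that $\|\nabla u_{v'}\|_{L^\infty}\le L+1$ on $[0,t]$ for all $v'\in\mathcal U$, as is the case for $t=0$. Then Lemma \ref{lip} applies on $[0,\min(t+t_1,T)]$. Since $\nabla u_{v'}\circ\psi_{v'}=\dot F_{v'}F_{v'}^{-1}$, it gives on this interval
$$
\|\nabla u_{v'}\|_{L^\infty}\le L+C(L,T)\delta_0\le L+1,
$$
provided that $\delta_0$ is small in terms of $L$ and $T$. We reach the time $T$ in finitely many steps, and Lemma \ref{lip} gives the estimate on the histories.
\end{proof}

\end{document}
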